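\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\WF}{\mathrm{WF}}

\begin{document}

\title[The growth of closed geodesics on Finsler 2-spheres]{The optimal growth rate of closed geodesics\\ on Finsler 2-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C22, 53E50, 37C27, 37E30}
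\keywords{Closed geodesics, Finsler metrics, Reeb flows, Birkhoff sections}

\begin{abstract}
We prove that a Finsler 2-sphere, reversible or not, has either exactly two prime closed geodesics, or at least $cT^2$ of length at most $T$ for all large $T$. The same alternative holds for every Reeb flow on a closed connected 3-manifold, which confirms a conjecture of Hryniewicz and the two-or-infinity conjecture. The main step is to show that every such flow has a Birkhoff section. The quadratic bound is optimal even for Riemannian metrics close to the round one.

\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}

By the work of Bangert \cite{Ban93}, Franks \cite{Fra92}, and Hingston \cite{Hin93}, every Riemannian 2-sphere has infinitely many closed geodesics. De Philippis, Marini, Mazzucchelli, and Suhr \cite[Theorem~1.5]{DMMS} proved the same for reversible Finsler 2-spheres. Reversibility cannot simply be dropped, since Katok \cite{Kat73} found Finsler metrics with only two prime closed geodesics.

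The quantitative problem concerns the number $N(T)\in[0,\infty]$ of prime closed geodesics of length at most $T$. We count them as closed orbits of the geodesic flow, and thus with their orientation. Hingston \cite{Hin93} obtained $N(T)\geq cT/\log T$ for Riemannian 2-spheres. Quadratic growth under a twist assumption follows from the work of Angenent \cite{Ang05} and of Hryniewicz--Momin--Salom\~ao \cite{HMS15}. The best general result so far is due to Albach \cite{Alb25}: every reversible Finsler 2-sphere satisfies
\begin{align}\label{e:Albach}
\liminf_{T\to\infty}\frac{\log N(T)}{\log T}\geq2.
\end{align}
His paper leaves two problems open. The first is a conjecture of Hryniewicz (see also \cite{Open26}), according to which a Reeb flow on a closed connected 3-manifold either has exactly two simple closed orbits or satisfies~\eqref{e:Albach}. This includes all non-reversible Finsler 2-spheres. The second is whether~\eqref{e:Albach} is sharp. Integrable examples do not decide this, as their closed geodesics come in continuous families.

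In this paper we solve both problems. All manifolds, forms, and metrics are $C^\infty$.

\subsection{Birkhoff sections}
Let $Y$ be a closed connected 3-manifold with a contact form $\lambda$. Its Reeb vector field $R$ is defined by $\lambda(R)=1$ and $\diff\lambda(R,\cdot)=0$. If $L$ is a finite union of closed orbits, we denote by $Y_L$ the compact manifold obtained by replacing each component of $L$ with the torus of its oriented normal directions. The Reeb flow lifts to a smooth flow on $Y_L$. A \textbf{cross-section} is a fiber of a fibration $Y_L\to S^1$ whose fibers are transverse to this flow. A \textbf{Birkhoff section} is an immersed compact surface in $Y$ whose boundary covers closed orbits, whose interior is embedded and transverse to $R$, and which meets every orbit within a bounded time.

\begin{thm}\label{t:section}
For every contact form on a closed connected 3-manifold $Y$, there is a finite union $L$ of closed Reeb orbits such that the flow on $Y_L$ has a cross-section. In particular, the Reeb flow has a Birkhoff section.
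\end{thm}

For generic contact forms, this was proved by Contreras--Mazzucchelli \cite{CM22} and by Colin--Dehornoy--Hryniewicz--Rechtman \cite{CDHR}, starting from the broken book decompositions of \cite{CDR23}. As in \cite{CDHR}, we verify Schwartzman's criterion, but we need neither broken books nor equidistribution. Our starting point is a theorem of Hutchings \cite{Hut22}, which provides a holomorphic curve of action $O(\sqrt k)$ through any $k$ points of $\R\times Y$. We let the points collide inside a disk transverse to the flow. Cylinders over closed orbits can account for only $O(\sqrt k)$ of them. The limit therefore has a branch that crosses the flow at the collision point, even when this point lies on a closed orbit.

\subsection{Closed geodesics on Finsler 2-spheres}
For a contact form $\lambda$, we denote by $N_\lambda(T)$ the number of simple closed Reeb orbits of period at most $T$.

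\begin{thm}\label{t:Reeb}
Let $\lambda$ be a contact form on a closed connected 3-manifold. Either its Reeb flow has exactly two simple closed orbits, or
\[
\liminf_{T\to\infty}\frac{N_\lambda(T)}{T^2}>0.
\]
\end{thm}

In particular, there are two or infinitely many simple closed orbits. After the work of Hofer--Wysocki--Zehnder \cite{HWZ03} and Cristofaro-Gardiner--Hutchings--Pomerleano \cite{CHP19}, this weaker alternative was established for non-degenerate contact forms in \cite{CDR23}, and for contact structures with torsion first Chern class in \cite{CHHL}. The general case is listed as open in \cite[Section~1.5]{Hut26}.

Finsler geodesic flows are Reeb flows on the unit tangent bundle. Theorem~\ref{t:Reeb}, together with \cite{DMMS} for the last sentence, thus gives the following statement.

\begin{thm}\label{t:Finsler}
Every Finsler 2-sphere either has exactly two prime closed geodesics, or satisfies $N(T)\geq cT^2$ for some $c>0$ and all large $T$. Every reversible one satisfies the second alternative.
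\end{thm}

\begin{rem}
Albach's proof of~\eqref{e:Albach} ends, as ours does, by counting the fractions in an interval, and the reversible case of Theorem~\ref{t:Finsler} should be credited to him. What is new in Theorem~\ref{t:Finsler} is that nothing is assumed on the metric.
\hfill\qed
\end{rem}

The function $T^2$ cannot be replaced by any faster one, and there is no uniform lower bound for $c$, even among Riemannian metrics near the round metric $g_0$.

\begin{thm}\label{t:sharp}
For every $\varepsilon>0$, there are Riemannian metrics on $S^2$, arbitrarily $C^\infty$-close to $g_0$, whose closed geodesics are all non-degenerate and satisfy
\[
N(T)\leq 6+\varepsilon\,(T+2)^2,\qquad\forall T>0.
\]
\end{thm}

We first construct a contact form with this property, and then show that it comes from a metric. Let $M$ be the unit tangent bundle of $(S^2,g_0)$, $\alpha_0$ its standard contact form, and $\iota(x,v)=(x,-v)$ the flip. A function or form $\alpha$ on $M$ is \textbf{odd} when $\iota^*\alpha=-\alpha$, and \textbf{even} when $\iota^*\alpha=\alpha$. We regard functions $f$ on $S^2$ as functions on $M$. Up to rescaling the fibers, the Reeb flow of $e^f\alpha_0$ is the geodesic flow of $e^{2f}g_0$.

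\begin{thm}\label{t:conjugacy}
For every odd 1-form $\alpha$ that is sufficiently $C^\infty$-close to $\alpha_0$, there are a function $f\in C^\infty(S^2)$ and a diffeomorphism $\Psi$ of $M$ such that $\alpha=\Psi^*(e^f\alpha_0)$. Moreover, $f\to0$ in $C^\infty$ as $\alpha\to\alpha_0$.
\end{thm}

In particular, the geodesic flow of a reversible Finsler metric near $g_0$ is smoothly conjugate to a Riemannian one. The use of the Nash--Moser theorem for conformal deformations of $g_0$ goes back to Guillemin's construction of Zoll metrics \cite{Gui76}. The recent preprint \cite{Ent26} employs it, in connection with a local return map, to produce positive Liouville entropy near $g_0$. An upper bound for $N(T)$ requires control of the flow on the whole of $M$.

\subsection{Organization of the paper}
Theorem~\ref{t:section} is proved in Section~\ref{s:sections}, and Theorem~\ref{t:Reeb} in Section~\ref{s:growth}. The last two sections are independent of these. Section~\ref{s:example} contains the construction of a contact form with few closed orbits, and Section~\ref{s:realization} the proofs of Theorems~\ref{t:conjugacy} and~\ref{t:sharp}.

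\section{Existence of Birkhoff sections}\label{s:sections}

We orient $Y$ by $\lambda\wedge\diff\lambda$, and denote the Reeb flow by $\phi_t$. A simple closed orbit is non-degenerate when no eigenvalue of its linearized return map is a root of unity. A contact form is non-degenerate when all its simple closed orbits are.

\subsection{Asymptotic cycles}
Let $L$ be a finite union of closed orbits. An invariant probability measure $\nu$ on $Y_L$ has an asymptotic cycle $[\nu]\in H_1(Y_L;\R)=H_1(Y\setminus L;\R)$. Its pairing with the class $y$ of a closed 1-form $\eta$ on $Y_L$ is
\[
y(\nu):=\int\eta(R)\,\diff\nu.
\]
We recall Schwartzman's criterion \cite{Sch57}: if some $y\in H^1(Y_L;\R)$ satisfies $y(\nu)>0$ for all $\nu$, then the flow on $Y_L$ has a connected cross-section. Indeed, we can take $y$ integral and primitive. Averaging $\eta$ along the flow for a long time, we achieve $\eta(R)>0$, and then $\eta$ integrates to the desired fibration. Under the same assumption, there is a Birkhoff section with boundary in $L$, see \cite{CDHR}.

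Let $\gamma$ be a simple closed orbit of period $T$. Oriented tubular coordinates around $\gamma$ determine a longitude $l$, a meridian $\mu$, and the rotation number $\theta\in\R$ of the linearized flow, measured in turns per period. We set
\[
[\gamma]:=l+\theta\mu\in H_1(Y\setminus L;\R).
\]
If $\gamma\not\subset L$, this is the usual homology class of $\gamma$. In all cases, every invariant probability measure on $Y_L$ lying over $\gamma$ has asymptotic cycle $[\gamma]/T$.

\begin{lem}\label{l:winding}
Let $R_j\to R$ be a $C^\infty$-convergent sequence of vector fields having $\gamma$ as a closed orbit. Let $\zeta_j$ be possibly iterated closed orbits of $R_j$ that are disjoint from $\gamma$ and converge, together with their periods, to the iterate $\gamma^m$. For large $j$, the class of $\zeta_j$ in the punctured tubular neighborhood of $\gamma$ is $m(l+\theta\mu)$.
\end{lem}

\begin{proof}
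In coordinates $(t,w)\in\R/\Z\times\C$, the orbit $\zeta_j$ is the graph of a nowhere vanishing $m$-periodic function $w_j$. Since $w=0$ is an orbit of $R_j$, we have $\dot w_j=A_j(t)w_j$, where $A_j$ converges uniformly to the matrix of the linearized equation along $\gamma$. Every subsequence of $w_j/|w_j(0)|$ thus subconverges to a nowhere vanishing $m$-periodic solution of the linearized equation. Such a solution has winding number $m\theta$.
\end{proof}

\subsection{Holomorphic currents}
We denote by $s$ and $\pi$ the projections of $\R\times Y$ onto its two factors. An almost complex structure $J$ on $\R\times Y$ is $\lambda$-compatible when it is $\R$-invariant, sends $\partial_s$ to $R$, and restricts to a $\diff\lambda$-compatible complex structure on $\ker\lambda$. A \textbf{current} will be a locally finite sum, with positive integer multiplicities, of irreducible $J$-holomorphic subvarieties of $\R\times Y$. We call a current $C$ \textbf{$\ell$-bounded} when
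\[
\int_C\diff\lambda\leq\ell,\qquad
\int_{C\cap\{a<s<b\}}\diff s\wedge\lambda\leq\ell\,(b-a),\qquad\forall a<b.
\]
Both integrands are non-negative on $C$, and their sum is its area form.

A local branch of $C$ is \textbf{trivial} when $\pi$ maps it into an orbit. If an $\ell$-bounded current has a trivial branch of multiplicity $m$, by unique continuation it contains $m$ times the product of $\R$ with the whole orbit. This orbit must then be closed, and its minimal period $T$ satisfies
\begin{align}\label{e:trivial}
mT\leq\ell.
\end{align}

When $\lambda$ is non-degenerate, a \textbf{curve} will be a $J$-holomorphic map from a possibly disconnected punctured compact Riemann surface, non-constant on each component, and asymptotic to a closed orbit as $s\to\pm\infty$ at each puncture. Its \textbf{action} is the sum of the periods at the positive ends. By Stokes' theorem, a curve of action at most $\ell$ defines an $\ell$-bounded current, and its negative ends have total period at most $\ell$.

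We shall use the following known results.

\begin{itemize}
\item[(H1)] \emph{Existence} \cite[Sections~1.3, 3, 4]{Hut22}. There are numbers $c_k(\lambda)$ such that $c_k(\lambda)^2/k\to2\int_Y\lambda\wedge\diff\lambda$, and $f\mapsto c_k(e^f\lambda)$ is $C^0$-continuous. If $\lambda$ is non-degenerate, $J$ is $\lambda$-compatible, and $\ell>c_k(\lambda)$, then any $k$ points of $\R\times Y$ lie on a curve of action at most $\ell$. The last property is part of the max-min definition of $c_k$.

\item[(H2)] \emph{Compactness}. If $(\lambda_j,J_j)\to(\lambda,J)$ in $C^\infty$, every sequence of $\ell$-bounded $J_j$-holomorphic currents subconverges to an $\ell$-bounded $J$-holomorphic current, and the supports converge locally in the Hausdorff sense. This is Taubes' version of Gromov compactness \cite[Proposition~3.3]{Tau98}; in the present form, it follows from the Federer--Fleming theorem, the monotonicity formula, and the regularity theorem of \cite{RT09}. If $(\lambda_j,J_j)=(\lambda,J)$ with $\lambda$ non-degenerate, a limit of curves of action at most $\ell$ is again a curve of action at most $\ell$, see \cite[Lemma~5.11]{Hut14}.

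\item[(H3)] \emph{Positivity of intersections} \cite{MW95}. Distinct holomorphic branches meet in isolated points, with positive multiplicities. In particular, if $\Delta$ is an embedded compact holomorphic disk with $\partial\Delta\cap\supp(C)=\varnothing$, then $C\cdot\Delta\geq\#(\supp(C)\cap\Delta)$. Being a homological quantity, $C\cdot\Delta$ equals $C_j\cdot\Delta_j$ for large $j$ whenever $C_j\to C$ as in (H2) and $\Delta_j\to\Delta$. The product of $\R$ with an orbit is holomorphic, and so the projection of a non-trivial branch intersects the orbits positively.

\item[(H4)] \emph{Asymptotic winding} \cite{HWZ95}. Consider a non-trivial end of a curve, asymptotic to $\gamma^m$. For large $|s|$, its slices project to loops disjoint from $\gamma$, of class $ml+w\mu$. We have $w\leq m\theta$ at a positive end, and $w\geq m\theta$ at a negative one.
\end{itemize}

\subsection{Non-trivial branches}
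Let $T_0>0$ be a lower bound for the periods of the closed orbits of all contact forms in a $C^\infty$-neighborhood of $\lambda$. Since $c_k(\lambda)=O(\sqrt k)$, we can fix $k$ and $\ell$ such that
\begin{align}\label{e:k}
c_k(\lambda)<\ell<kT_0.
\end{align}
From now on, we only consider forms $e^f\lambda$ that lie in this neighborhood and satisfy $c_k(e^f\lambda)<\ell$.

\begin{lem}\label{l:branch}
Let $(\lambda_j,J_j)\to(\lambda',J')$, with all $\lambda_j$ non-degenerate. For each $z\in Y$, there are $J_j$-holomorphic curves of action at most $\ell$ that subconverge to a current with a non-trivial branch through $(0,z)$.
\end{lem}

\begin{proof}
By the local existence theorem for holomorphic disks \cite{Sik94}, there are embedded $J_j$-holomorphic disks $\Delta_j$ through $(0,z)$ that converge to an embedded $J'$-holomorphic disk $\Delta$ tangent to $\ker\lambda$ at $(0,z)$. We choose $k$ distinct points of $\Delta_j$ within distance $1/j$ from $(0,z)$. By (H1), they lie on a curve $C_j$ of action at most $\ell$. By (H2), a subsequence converges to an $\ell$-bounded current $C$ passing through $(0,z)$.

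Assume that $C$ has no non-trivial branch at this point. Near $(0,z)$ it is then $m$ times the strip over the orbit of $z$, and $m<k$ by~\eqref{e:trivial} and~\eqref{e:k}. We shrink the disks so that $\Delta$ meets $\supp(C)$ only at $(0,z)$. The intersection is transverse, and (H3) gives the contradiction $m=C\cdot\Delta=C_j\cdot\Delta_j\geq k$ for large $j$.
\end{proof}

\subsection{Positive cohomology classes}
We choose a countable dense subset of $\{(x,T)\in Y\times(0,\infty)\ |\ \phi_T(x)=x\}$, and denote by $\OO=\{\gamma_1,\gamma_2,\dots\}$ the underlying simple closed orbits. We fix non-degenerate forms $\lambda_j=e^{f_j}\lambda$ such that $f_j\to0$ in $C^\infty$, and $f_j$ and $\diff f_j$ vanish along $\gamma_i$ for $i\leq j$. They are given by the usual genericity argument: one first perturbs the 2-jet along these orbits so as to make them non-degenerate, and then perturbs keeping that 2-jet fixed. Each orbit in $\OO$ is thus an orbit of the Reeb vector field $R_j$ of $\lambda_j$ for large $j$. We also fix compatible structures $J_j\to J$.

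\begin{prop}\label{p:classes}
For each $z\in Y$ there are an open neighborhood $U$ of $z$, a finite union $L$ of closed orbits, and a sequence $y_j\in H^1(Y_L;\R)$ such that
\[
\liminf_{j\to\infty}y_j(\nu)\geq0
\]
for every ergodic probability measure $\nu$ on $Y_L$. The inequality is strict if the projection of $\nu$ to $Y$ gives positive mass to $U$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{l:branch} in two ways. For each fixed $j$, we apply it to the constant sequence equal to $(\lambda_j,J_j)$, and obtain by (H2) a $J_j$-holomorphic curve with a non-trivial branch through $(0,z)$. We also apply it to $(\lambda_j,J_j)\to(\lambda,J)$. Let $C_j$ be the union of the two resulting $J_j$-holomorphic curves, with the trivial components removed. It has action at most $2\ell$ and passes through $(0,z)$. After extracting a subsequence, the following hold:
\begin{itemize}
\item $C_j$ converges to a current $C$ with a non-trivial branch through $(0,z)$, since the removed components only have trivial limits;
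\item the number of ends of $C_j$ is constant, and their asymptotic orbits converge to iterates of closed orbits of $R$, whose union we call $L$;
\item the closures of the sets $\pi(C_j)$ have a Hausdorff limit $Z\subset Y$.
\end{itemize}
For large $j$, the projection of $C_j$ is a 2-cycle relative to a tubular neighborhood of $L$. We define $y_j\in H^1(Y\setminus L;\R)$ to be its Poincar\'e dual. Given a compact subset of $Y\setminus L$, for large $j$ we have $y_j(c)=\pi(C_j)\cdot c$ for all loops $c$ in that subset.

Let $\PP\supset L$ be the compact union of the closed orbits of $R$ of period at most $2\ell$. We choose a flow box $D\times[-\epsilon,\epsilon]$ centered at $z$, and define $U$ to be its interior. We consider the orbit segments $I_x=\{x\}\times[-\epsilon,\epsilon]$ and the holomorphic squares $\Delta_x=[-\epsilon,\epsilon]\times I_x$, for $x\in D$. If first $\epsilon$ and then $D$ are small enough, these squares only meet the branches of $C$ through $(0,z)$, and the non-trivial branches avoid every $\partial\Delta_x$. Such a branch has positive intersection number with $\Delta_z$, and hence with every $\Delta_x$. A trivial branch can only meet $\Delta_z$, and only exists if $z\in\PP$. Therefore:
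\begin{itemize}
\item[$(*)$] Let $I^j$ be orbit segments of $R_j$ converging to $I_x$. If either $I_x\cap\PP=\varnothing$, or $I^j=I_x$ for large $j$, then $\pi(C_j)$ meets $I^j$ for large $j$.
\end{itemize}
Indeed, this follows from (H3) unless $x=z\in\PP$, and in that case $z\in\pi(C_j)\cap I^j$.

We now fix an ergodic measure $\nu$, and distinguish two cases.

\vspace{5pt}

\emph{Case 1: $\nu$ lies over a simple closed orbit $\gamma$.} It suffices to show that $\liminf y_j([\gamma])$ is non-negative, and is at least $1$ if $\gamma$ meets $U$. If $\gamma\notin\OO$, then $\gamma$ is a limit of orbits in $\OO$ that are not contained in $L$. By Lemma~\ref{l:winding} these eventually have class $[\gamma]$, and they meet $U$ if $\gamma$ does. We can thus assume that $\gamma\in\OO$.

We truncate $C_j$ at a very large value of $|s|$ and project it to a 2-chain $S$ in $Y$. Each end in the tubular neighborhood of $\gamma$ contributes to $\partial S$, with its sign $\pm$, a loop of some class $ml+w\mu$. We represent $l$ and $\mu$ on the boundary of this neighborhood. By intersecting $\partial S$ with a disk bounded by $\mu$ and with an annulus joining $l$ to $\gamma$, we find
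\[
y_j(\mu)=\sum\pm m,\qquad y_j(l)=S\cdot\gamma-\sum\pm w.
\]
Hence
\begin{align}\label{e:hidden}
y_j([\gamma])=S\cdot\gamma+\sum\pm(m\theta-w).
\end{align}
If an end is asymptotic to an orbit disjoint from $\gamma$, its term in the sum vanishes for large $j$ by Lemma~\ref{l:winding}. If it is asymptotic to $\gamma^m$, its term is at least $-m|\theta_j-\theta|$ by (H4), where $\theta_j\to\theta$ is the rotation number of $\gamma$ for $R_j$. The sum of the multiplicities $m$ is at most $4\ell/T_0$. Finally, $S\cdot\gamma\geq0$ by (H3), and $S\cdot\gamma\geq1$ for large $j$ by $(*)$ if $\gamma$ meets $U$. The claim follows from~\eqref{e:hidden}.

\vspace{5pt}

\emph{Case 2: $\nu$ does not lie over a closed orbit.} Let $Q\subset Y\setminus\PP$ be compact. There is $\hbar>0$ such that, for large $j$,
\[
\int_{C_j\cap\{|s-s_0|<1\}}\diff\lambda_j\geq\hbar
\qquad\mbox{whenever $C_j$ meets $\{s_0\}\times Q$}.
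\]
Otherwise, translates of the $C_j$'s would subconverge to a $2\ell$-bounded current with a trivial branch over a point of $Q$, contradicting~\eqref{e:trivial}. It follows that $C_j\cap(\R\times Q)$ is contained in at most $2\ell/\hbar$ slabs of the form $\{|s-s_0|\leq2\}$. This has two consequences.
\begin{itemize}
\item[(a)] For each loop $c\subset Y\setminus\PP$, the sequence $y_j(c)$ is bounded. Indeed, $y_j(c)$ is the integral over $C_j$ of a fixed 2-form supported in a compact set $Q$ as above, and the area of $C_j$ over $Q$ is bounded.
\item[(b)] The set $Z$ meets each compact orbit segment $I\subset Y\setminus\PP$ in finitely many points. Indeed, let $Q$ be a neighborhood of $I$. We translate each of the slabs to $\{|s|\leq2\}$ and pass to a subsequence, obtaining finitely many limit currents. They have no trivial branch over $I$, and so they meet $[-2,2]\times I$ in a finite set. The projection of this set contains $Z\cap I$.
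\end{itemize}

Let $x$ be a recurrent point whose orbit equidistributes to $\nu$. It is a non-periodic point of $Y\setminus L$. By (b), after moving $x$ along its orbit, we can find a closed ball $B$ around $x$ disjoint from $Z\cup\PP$. We choose $t_n\to\infty$ with $\phi_{t_n}(x)$ in the interior of $B$, and close up the arc $\phi_{[0,t_n]}(x)$ inside $B$. The resulting loops $c_n\subset Y\setminus\PP$ satisfy $[c_n]/t_n\to[\nu]$. For large $n$, the arc crosses the flow box at least $\kappa t_n$ times, where $\kappa\geq0$ can be taken positive if $\nu(U)>0$.

We fix such an $n$. For large $j$, the loop $c_n$ is homotopic to a nearby loop made of an orbit segment of $R_j$ and of a path in $B$. This path avoids $\pi(C_j)$. By (H3) and $(*)$, we obtain $y_j(c_n)\geq\kappa t_n$ for large $j$. By (a), the functionals $y_j$ are uniformly bounded on the finite dimensional span of the classes $[c_n]$, which contains $[\nu]$. We can therefore let $n\to\infty$, and conclude that $\liminf y_j(\nu)\geq\kappa$.
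\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:section}]
We cover $Y$ with finitely many of the open sets given by Proposition~\ref{p:classes}, and denote by $L$ the union of the associated links. We pull back the associated sequences of classes to $Y_L$ and add them. This gives $y_j\in H^1(Y_L;\R)$ such that $\liminf y_j(\nu)>0$ for every ergodic $\nu$ on $Y_L$.

The asymptotic cycles of all invariant probability measures form a compact convex subset $\KK$ of the finite dimensional space $H_1(Y_L;\R)$. Its extreme points are classes of ergodic measures, and each point of $\KK$ is a finite convex combination of extreme points. Hence $y_j$ is eventually positive at any given point of $\KK$, and so $0\notin\KK$. A class separating $\KK$ from the origin satisfies Schwartzman's criterion.
\end{proof}

\section{Quadratic growth}\label{s:growth}

Every Reeb flow on a closed 3-manifold has at least two simple closed orbits \cite{CH16}. In order to prove Theorem~\ref{t:Reeb}, we can therefore assume throughout this section that there are at least three, and that $N_\lambda(T)<\infty$ for all $T$.

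\subsection{The return map}
Let $\Sigma\subset Y_L$ be a connected cross-section, with return map $\psi$ and bounded return time $\tau$. On the interior of $\Sigma$, the form $\diff\lambda$ is an area form of finite total area, and
\begin{align}\label{e:exact}
\psi^*\lambda-\lambda=\diff\tau.
\end{align}
We collapse each boundary circle of $\Sigma$ to a point. We obtain a closed oriented surface $\overline\Sigma$ and an orientation and area preserving homeomorphism of it, still denoted by $\psi$. Its periodic orbits correspond bijectively to the simple closed Reeb orbits. By our assumptions, $\psi$ has at least three periodic points, and each iterate has finitely many fixed points.

\begin{lem}\label{l:infinite_order}
There is a finite invariant set $P\subset\overline\Sigma$, with at least three points and containing the collapsed circles, such that $\psi$ has infinite order in the mapping class group of $S:=\overline\Sigma\setminus P$.
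\end{lem}

\begin{proof}
We start with any finite invariant set $P$ with at least three points and containing the collapsed circles. Assume that some iterate $g=\psi^m$ is isotopic to the identity relative to $P$. The flux of the isotopy through a loop $c\subset S$ is $\int_{g(c)}\lambda-\int_c\lambda$, which vanishes by~\eqref{e:exact}. Such loops generate $H_1(\overline\Sigma)$, and so $g$ has zero mean rotation vector. It also has at least three fixed points. An area preserving homeomorphism with these properties has infinitely many periodic points, by Franks \cite{Fra92,Fra96} on the sphere and by Le Calvez \cite{LC06} in positive genus.

Thus $g$ has a periodic point that is not fixed. Let $P'$ be the union of $P$ with the $\psi$-orbit of this point. The class of $g$ relative to $P'$ is non-trivial, and becomes trivial upon forgetting $P'\setminus P$. Since $\chi(S)<0$, the Birman exact sequence \cite[Theorem~9.1]{FM12} identifies it with an element of a braid group of $S$. This group is torsion-free, being the fundamental group of an aspherical manifold. Hence $P'$ has the required property.
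\end{proof}

\subsection{Dehn twists}
We shall use the Poincar\'e--Birkhoff theorem in the following form, see \cite[Section~2.4]{LC20}. Consider a homeomorphism of the closed annulus that is isotopic to the identity, and such that every essential simple loop in the interior meets its image. Then every irreducible fraction $p/q$ strictly between the two boundary rotation numbers of a lift is the rotation number of a $q$-periodic point. We apply it in an annular covering of $S$, an idea that appears in the work of Le Calvez--Sambarino and Le Calvez (see \cite[Section~1.4]{LC20}).

\begin{lem}\label{l:Dehn}
Assume that $g=\psi^m|_S$ is isotopic to a non-empty product of non-zero powers of Dehn twists along disjoint, pairwise non-isotopic, essential, non-peripheral simple loops. Then each irreducible fraction $p/q\in(0,1)$ determines a fixed point of $g^q$, and distinct fractions determine distinct $g$-orbits.
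\end{lem}

\begin{proof}
We equip $S$ with a complete hyperbolic metric of finite area, with universal covering $\D$. Lifts of homeomorphisms of $S$ extend to $\overline\D$, and their boundary values do not change under isotopy \cite{CC15}. We fix a lift of one of the twisting annuli, and a generator $A$ of its stabilizer in the deck group. It is a primitive hyperbolic element, whose pair of fixed points we denote by $F\subset\partial\D$.

The chosen lift of the annulus is adjacent to two lifts of components of the complement of the twisting annuli. These components have negative Euler characteristic, and so the two regions accumulate at points of the two respective arcs of $\partial\D\setminus F$. The product of twists has a lift equal to the identity on the first region and to $A^n$ on the second one, with $n\neq0$. Up to inverting $A$, we have $n\geq1$. The corresponding lift $\widetilde g$ of $g$ commutes with $A$. It induces a homeomorphism $\widehat g$ of the closed annulus $(\overline\D\setminus F)/A$, with boundary rotation numbers $0$ and $n$.

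If an essential simple loop in the interior were disjoint from its image under $\widehat g$, the same would hold for a smooth one. The two loops would bound a compact annulus of positive $\diff\lambda$-area, contradicting~\eqref{e:exact} and Stokes' theorem. The Poincar\'e--Birkhoff theorem thus provides a fixed point $x\in\D$ of $h:=A^{-p}\widetilde g^{\,q}$. Since $0<p/q<n$, the fixed point set in $\partial\D$ of any positive power of $h$ is exactly $F$.

Let $x'$ and $h'$ be associated with a second fraction $p'/q'$, and assume that $x$ and $x'$ project to the same $g$-orbit. Then $x'=a(x)$, where $a=b\,\widetilde g^{\,i}$ for some deck transformation $b$ and some $i\in\Z$. The maps $a h^{q'}a^{-1}$ and $(h')^{q}$ are lifts of $g^{qq'}$ that fix $x'$, and so they are equal. Comparing their fixed points in $\partial\D$, we see that $a$, and hence $b$, preserves $F$. Therefore $b$ is a power of $A$, and $a$ commutes with $h$. We obtain $h^{q'}=(h')^q$, that is, $pq'=p'q$.
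\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Reeb}]
We apply the Nielsen--Thurston classification \cite[Chapter~13]{FM12} to the mapping class given by Lemma~\ref{l:infinite_order}. If it has a pseudo-Anosov component, the number of periodic orbits of $\psi|_S$ of period at most $Q$ grows exponentially with $Q$, see \cite[Section~7]{Boy94}. Otherwise, since the class has infinite order, some iterate $\psi^m$ satisfies the assumption of Lemma~\ref{l:Dehn}. The number of irreducible fractions in $(0,1)$ with denominator at most $Q/m$ is asymptotic to $3Q^2/(\pi m)^2$, and each $\psi$-orbit contains at most $m$ orbits of $\psi^m$.

In both cases, $\psi|_S$ has at least $cQ^2$ periodic orbits of period at most $Q$, for some $c>0$ and all large $Q$. They give distinct simple closed Reeb orbits of period at most $Q\max\tau$.
\end{proof}

\section{A contact form with few closed orbits}\label{s:example}

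\subsection{Resonant tori}
Let $\alpha$ be an odd contact form on $M$ with Reeb vector field $R$, and set $\T=\R/2\pi\Z$. A \textbf{twist chart} is an open subset of $M$ with coordinates $(r,\varphi,t)\in(r_1,r_2)\times\T^2$ in which
\[
\diff\alpha=\diff\big(r\,\diff\varphi+h(r)\,\diff t\big),\qquad h''\neq0\mbox{ everywhere}.
\]
In such a chart, $R$ is parallel to $\partial_t-h'(r)\partial_\varphi$. A torus $\{r=r_0\}$ is \textbf{resonant} when its slope $h'(r_0)$ is rational. It is then filled by closed orbits with a common minimal period, which we call the period of the torus. Nearby closed orbits of bounded period lie on the torus, and so two resonant tori are equal or disjoint. After a linear change of the angles, any resonant torus is the set $\{r=0\}$ in a twist chart with $h(0)=h'(0)=0$ and $\diff t(R)>0$.

We call $\alpha$ \textbf{admissible} when each simple closed orbit either is non-degenerate or lies on a resonant torus, and $\iota$ preserves no resonant torus. We denote by $n_\alpha(T)$ the number of non-degenerate simple closed orbits of period at most $T$, plus four times the number of resonant tori of period at most $T$.

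The next lemma replaces a resonant torus with the phase portrait of a pendulum. This creates infinitely many new resonant tori, but they contribute little to $n_\alpha$.

\begin{lem}\label{l:break}
Let $\alpha$ be admissible, $\Theta$ a resonant torus, and $\eta>0$. There is an admissible $\alpha'$, arbitrarily $C^\infty$-close to $\alpha$, such that
\begin{itemize}
\item[(i)] $n_{\alpha'}(T)\leq n_\alpha(T)+\eta T^2$ for all $T>0$;
\item[(ii)] each resonant torus of $\alpha'$ of period at most $1/\eta$ is a resonant torus of $\alpha$ different from $\Theta$, with the same period.
\end{itemize}
\end{lem}

\begin{proof}
Let $W=(-\delta,\delta)\times\T^2$ be a twist chart around $\Theta$, normalized as above and disjoint from $\iota(W)$. Let $\sigma=\pm1$ be the sign of $h''$, and $\chi$ an even cutoff function supported in $(-\delta,\delta)$ and equal to $1$ near $0$. We take first $\delta$ and then $\epsilon>0$ small, and set
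\[
\beta:=\epsilon\chi(r)(1+\sigma\sin^2\varphi)\,\diff t,\qquad
\alpha':=\alpha+\beta-\iota^*\beta.
\]
The set $W$ is still invariant. In it, the Reeb orbits of $\alpha'$, parametrized by $t$, are the graphs of the orbits of the autonomous Hamiltonian
\[
G(r,\varphi)=h(r)+\epsilon\chi(r)(1+\sigma\sin^2\varphi).
\]
We assume that $\sigma=1$; otherwise, the same analysis applies to $-G$. For small $\epsilon$ we have $G_{rr}>0$, and $G_r$ vanishes exactly on $\{r=0\}$. Hence $G$ has four critical points: two saddles and two minima. They give four closed orbits, whose periods are not smaller than that of $\Theta$. They are non-degenerate if we choose $\epsilon$ such that the frequency $(2\epsilon|h''(0)|)^{1/2}$ at the minima is irrational.

The separatrices carry no other closed orbits. The remaining orbits of $G$ are circles, which fill two outer annuli and two punctured disks. Let $\TT$ be their period, as a function of the energy $E$. Action-angle coordinates on one of these four regions define a twist chart provided $\diff\TT/\diff E$ never vanishes, and the slopes are then $\pm2\pi/\TT$.

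In the outer annuli, the circles are graphs over $\varphi$, and
\[
\TT=\int_0^{2\pi}\frac{\diff\varphi}{|G_r|},\qquad
\frac{\diff\TT}{\diff E}=-\int_0^{2\pi}\frac{G_{rr}}{|G_r|^3}\,\diff\varphi<0.
\]
For small $\epsilon$, the disks lie in $\{\chi=1\}$. We choose a coordinate $\rho$ with $h=\rho^2$ and $r'(\rho)>0$. The even part of $r'(\rho)$ has the form $m(\rho^2)$, with $m$ smooth and positive. The circles are given by $\rho^2+\epsilon\sin^2\varphi=\epsilon e$, with $e\in(0,1)$. Since $\TT$ is the derivative of the enclosed area with respect to the energy, the substitution $\rho=\sqrt{\epsilon e}\cos u$, $\sin\varphi=\sqrt e\sin u$ gives
\[
2\sqrt\epsilon\,\TT=\int_0^{2\pi}\frac{m(\epsilon e\cos^2u)}{(1-e\sin^2u)^{1/2}}\,\diff u.
\]
The derivative of the right-hand side with respect to $e$ is
\[
\epsilon\int_0^{2\pi}\frac{m'\cos^2u}{(1-e\sin^2u)^{1/2}}\,\diff u
+\frac12\int_0^{2\pi}\frac{m\sin^2u}{(1-e\sin^2u)^{3/2}}\,\diff u.
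\]
The first term is $O(\epsilon)$ uniformly in $e$, because $\cos^2u\leq1-e\sin^2u$. The second one is at least $\frac\pi2\min m$. Thus $\diff\TT/\diff E\neq0$ for small $\epsilon$. Nothing changes near the complement of $W\cup\iota(W)$, and we conclude that $\alpha'$ is admissible.

In each of the four regions the slope is strictly monotone, and its absolute value lies in $(0,b]$, where $b=O(\delta+\sqrt\epsilon)$ is as small as we wish. A torus of slope $p/q$, in lowest terms, has period at least $q\ell_0$, where $\ell_0>0$ does not depend on the small parameters $\delta$ and $\epsilon$. Each region therefore contains at most
\begin{align}\label{e:Farey}
\sum_{1\leq q\leq T/\ell_0}bq\leq b\,T^2/\ell_0^2
\end{align}
resonant tori of period at most $T$, and none of period less than $\ell_0/b$. The four new non-degenerate orbits in $W$ are compensated in $n_{\alpha'}$ by the loss of $\Theta$, and likewise in $\iota(W)$. Both (i) and (ii) follow by taking $b$ small.
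\end{proof}

\subsection{The iteration}

\begin{prop}\label{p:example}
For every $\varepsilon>0$, there is a non-degenerate odd contact form $\alpha$, arbitrarily $C^\infty$-close to $\alpha_0$, such that $N_\alpha(T)\leq6+\varepsilon(T+2)^2$ for all $T>0$.
\end{prop}

\begin{proof}
Let $p:M\to[-1,1]$ be the Clairaut integral of $g_0$, that is, the vertical component of $x\times v$. On $\{|p|<1\}$ we have coordinates $(p,\varphi,t)$, where $\varphi$ is the longitude at which the oriented great circle crosses the equator northwards, and $t$ is the arclength from that crossing. In these coordinates,
\[
\alpha_0=p\,\diff\varphi+\diff t,\qquad\iota(p,\varphi,t)=(-p,\varphi+\pi,\pi-t).
\]
We start with the odd form $(1+\kappa p^2)\alpha_0$, for a small irrational $\kappa>0$. The set $\{|p|<1\}$ is a twist chart with $r=p+\kappa p^3$ and slope $2\kappa p/(1+3\kappa p^2)$. The two orbits $\{p=\pm1\}$ are non-degenerate, since their linearized return maps are rotations by $\pm2\kappa/(1+\kappa)$ turns. As in~\eqref{e:Farey}, the resonant tori other than $\{p=0\}$ of period at most $T$ number $O(\kappa T^2)$.

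The only resonant torus preserved by $\iota$ is $\{p=0\}$. Around this torus, the form $\beta$ in the proof of Lemma~\ref{l:break} is already odd, and we add it without the term $-\iota^*\beta$. The flip exchanges the two outer annuli, as well as the two disks. We thus obtain an admissible form $\alpha_*$, arbitrarily close to $\alpha_0$, with $n_{\alpha_*}(T)\leq6+\varepsilon T^2/2$.

We now construct admissible forms $\alpha_j$, $j\geq1$, having no resonant torus of period at most $j+1$. Each one is obtained from the previous one, starting from $\alpha_*$, by finitely many applications of Lemma~\ref{l:break} with $\eta\leq1/(j+1)$; by (ii), each application reduces the number of such tori. We keep the sum of all the parameters $\eta$ below $\varepsilon/2$, so that
\[
n_{\alpha_j}(T)\leq6+\varepsilon T^2,\qquad\forall T>0.
\]
The closed orbits of $\alpha_j$ of period at most $j+1$ are non-degenerate. By compactness and the implicit function theorem, $\alpha_j$ has a closed neighborhood $\mathcal U_j$ whose elements $\alpha$ satisfy $N_\alpha(j)\leq n_{\alpha_j}(j+1)$, and have no closed orbit, simple or iterated, of period at most $j$ whose linearized return map has the eigenvalue $1$. We choose the successive perturbations so small that $\alpha_i$ lies in the interior of $\mathcal U_j$ for all $i\geq j$, and that $\alpha_i$ converges in $C^\infty$ to a form close to $\alpha_0$. The limit belongs to every $\mathcal U_j$, and has the required properties.
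\end{proof}

\section{From contact forms to Riemannian metrics}\label{s:realization}

We use tame Fr\'echet spaces and smooth tame maps in the sense of Hamilton \cite{Ham82}. We recall that differential operators, compositions, inverses of diffeomorphisms, and flows for bounded time are all smooth tame.

\subsection{The cohomological equation}
Let $X,H,V$ be the standard frame on $M$, where $X$ is the geodesic vector field of $g_0$ and $V$ generates the rotation of the fibers. These vector fields preserve the volume, and
\[
[V,X]=H,\qquad[V,H]=-X,\qquad[X,H]=V.
\]
We declare the frame to be orthonormal. All three vector fields commute with the Laplacian $-(X^2+H^2+V^2)$. The Reeb vector field of $\alpha_f:=e^f\alpha_0$, for $f\in C^\infty(S^2)$, is
\[
X_f=e^{-f}\big(X+(Hf)V\big),
\]
and we denote its flow by $\phi^f_t$.

A complex function $u$ on $M$ has degree $k$ when $Vu=iku$. It is then even or odd according to the parity of $k$, and $X_fu$ is a sum of functions of degrees $k\pm1$; see \cite{PSU23} for this calculus, which goes back to Guillemin--Kazhdan. We denote by $\Pi$ the orthogonal projection onto the even degrees $k\geq2$, and by $\Pi'$ the one onto the odd degrees $k\geq1$. Both commute with the Laplacian, and so are bounded on all Sobolev spaces. We set $\HH:=\Pi\, C^\infty(M,\C)$, and consider the operators
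\[
D_f:=\Pi X_f:C^\infty(M,\C)\to\HH.
\]

\begin{lem}\label{l:round}
The operator $D_0$ has a right inverse $S_0$ that is bounded in every Sobolev norm.
\end{lem}

\begin{proof}
The commutation relations give $XV^2X-VX^2V=V^2-X^2$, and hence the Pestov identity
\[
\|XVv\|^2=\|Vv\|^2+\|VXv\|^2-\|Xv\|^2
\]
for the $L^2$ norm. Any $w\in\HH$ has the form $w=Vv$ with $v\in\HH$. Since $Xv$ is odd, we have $\|VXv\|\geq\|Xv\|$, and so $\|Xw\|\geq\|w\|$. This means that $D_0D_0^*\geq1$ on $\HH$. The operator $S_0:=D_0^*(D_0D_0^*)^{-1}$ is therefore well defined, with norm at most $1$, on the intersection of $\HH$ with each eigenspace of the Laplacian, and takes values in the same eigenspace.
\end{proof}

We cannot pass from $D_0$ to $D_f$ by a Neumann series, since $D_f-D_0$ loses a derivative. We shall first invert $D_f$ up to a smoothing error, by transporting the singularities along the flow to the negative degrees, where $\Pi$ removes them. We call a family of operators $K_f$ \textbf{tame smoothing} when its Schwartz kernel is a smooth tame function of $f$ with values in $C^\infty(M\times M,\C)$. This property is preserved by composition, on either side, with fixed pseudodifferential operators, with $\Pi$, $S_0\Pi$, $X_f$, and with averages of $(\phi_t^f)^*$ over bounded time intervals.

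\begin{lem}\label{l:parametrix}
For $f$ near $0$, there are a smooth tame family of linear maps $B_f$ and a tame smoothing family $K_f$ with values in $\HH$ such that $D_fB_f=\Pi-K_f$.
\end{lem}

\begin{proof}
We consider the open cone $\Gamma:=\{\zeta\in\mathrm T^*M\ |\ \zeta(V)<-|\zeta|/2\}$, and choose a pseudodifferential operator $P$ of order zero such that
\[
\WF(P)\cap\Gamma=\varnothing,\qquad\WF(1-P)\subset\{\zeta(V)<0\}.
\]
In a local trivialization of $M\to S^2$, the operator $\Pi$ is a Fourier multiplier in the fiber variable supported on positive frequencies. The distributions in its range thus have wave front set in $\{\zeta(V)\geq0\}$. Hence $(1-P)^*\Pi$ and its adjoint $\Pi(1-P)$ are smoothing.

On the covectors with $\zeta(X)=0$, the flow $\phi^0_t$ rotates the pair $(\zeta(H),\zeta(V))$ with unit speed. Every non-zero such covector is therefore carried into $\Gamma$ at some time. By compactness, there are finitely many pseudodifferential operators $Q_i$ of order zero with $\sum Q_i=1$, and functions $\chi_i\in C^\infty_c(\R)$ with integral $1$, such that
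\begin{align}\label{e:transport}
\zeta\in\WF(Q_i),\quad\zeta(X)=0,\quad t\in\supp(\chi_i)
\qquad\Longrightarrow\qquad(\phi_t^0)^*\zeta\in\Gamma.
\end{align}
We set
\begin{gather*}
A_{i,f}:=\int\chi_i(t)\,(\phi_t^f)^*\,\diff t,\qquad
K_f:=\sum_i\Pi A_{i,f}Q_i,\\
B_f:=-\sum_i\int\chi_i(t)\int_0^t(\phi_{t'}^f)^*Q_i\,\diff t'\,\diff t.
\end{gather*}
Then $X_fB_f=\sum(1-A_{i,f})Q_i$, and so $D_fB_f=\Pi-K_f$. It remains to prove that each $PA_{i,f}Q_i$ is tame smoothing.

We insert fine microlocal partitions of unity on both sides of $A_{i,f}$. Up to tame smoothing terms and to compositions with fixed operators, we are reduced to operators of the form $b_1(D)\,a_1A_{i,f}\,a_2\,b_2(D)$. Here, $a_1,a_2$ are cutoff functions in coordinate charts, $b_1(D),b_2(D)$ are conic Fourier cutoffs, and the supports of $a_1b_1$ and $a_2b_2$ lie in small conic neighborhoods of $\WF(P)$ and $\WF(Q_i)$ respectively. On the Fourier side, the kernel of such an operator is a constant multiple of
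\begin{align}\label{e:oscillatory}
b_1(\xi)\,b_2(\eta)\iint e^{\sqrt{-1}\,(\phi_t^f(x)\cdot\eta-x\cdot\xi)}\,\chi_i(t)\,a_1(x)\,a_2(\phi_t^f(x))\,\diff x\,\diff t.
\end{align}
The gradient of the phase with respect to $(x,t)$ is $\big((\phi_t^f)^*\eta-\xi,\ \eta(X_f)\big)$. For $f=0$, condition~\eqref{e:transport} and homogeneity show that its norm is at least $c(|\xi|+|\eta|)$, with $c>0$, on a conic neighborhood of the support. The bound persists when $\phi^f$ is $C^1$-close to $\phi^0$.

We integrate by parts $n$ times. The resulting integrand involves products of derivatives of $\phi^f$ and $\diff\phi^f$ of total order at most $n$. By the interpolation inequalities, \eqref{e:oscillatory} is bounded by
\[
C_n\big(1+\|\phi^f\|_{C^{n+1}}\big)\big(1+|\xi|+|\eta|\big)^{-n}.
\]
Taking $n=r+7$ and integrating over $(\xi,\eta)\in\R^6$, we obtain a tame bound for the $C^r$ norm of the Schwartz kernel. A derivative of order $d$ with respect to $f$ produces integrals with the same phase, whose amplitudes are smooth tame and polynomial of degree at most $d$ in $\eta$. They are estimated in the same way, with $n=r+d+7$.
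\end{proof}

\begin{prop}\label{p:cohomological}
For $f$ near $0$ and every real even function $h$ on $M$, the equation
\[
X_fu+w=h
\]
has a real solution with $u$ odd and $w\in C^\infty(S^2)$, which is linear in $h$ and smooth tame in $(f,h)$.
\end{prop}

\begin{proof}
On $\HH$, Lemmas~\ref{l:round} and~\ref{l:parametrix} give
\[
D_f(B_f+S_0K_f)=1+E_f,\qquad E_f:=(D_f-D_0)S_0K_f.
\]
The family $E_f$ is tame smoothing, takes values in $\HH$, and vanishes at $f=0$. For $f$ near $0$, its operator norm on $L^2$ is thus at most $1/2$. If $k\in\HH$, the function $k':=(1+E_f)^{-1}k$ satisfies $k'=k-E_fk'$. Hence $k'\in\HH$, and
\[
\|k'\|_{C^r}\leq\|k\|_{C^r}+C_r\big(1+\|f\|_{C^{r+r_0}}\big)\|k\|_{L^2},
\]
with $r_0$ independent of $r$. The family $(1+E_f)^{-1}$ is therefore tame, and so smooth tame \cite[Theorem~II.3.1.1]{Ham82}. We obtain a smooth tame right inverse $S_f:=(B_f+S_0K_f)(1+E_f)^{-1}$ of $D_f$.

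We set $v:=\Pi'S_f\Pi h$. Since $X_f$ shifts the degrees by $\pm1$, we have $\Pi X_f\Pi'=\Pi X_f$, and $X_fv$ only involves even degrees $k\geq0$. Thus $X_fv-\Pi h$ has degree zero. Since $h$ is real and even, $h-2\,\mathrm{Re}(\Pi h)$ has degree zero as well. The functions $u:=2\,\mathrm{Re}(v)$ and $w:=h-X_fu$ are the desired solution.
\end{proof}

\subsection{The conjugacy}

\begin{proof}[Proof of Theorem~\ref{t:conjugacy}]
The flip $\iota$ is an isometry of $M$. A small $\iota$-invariant vector field $Z$ thus defines a diffeomorphism $\Psi_Z:=\exp\circ Z$ that commutes with $\iota$. We consider the smooth tame map
\[
\Phi(Z,f):=\Psi_Z^*\alpha_f,
\]
with values in the odd 1-forms. Invariant vector fields and odd 1-forms are tame direct summands of spaces of sections, and hence tame spaces. We have $\Phi(0,0)=\alpha_0$ and
\[
\diff\Phi(Z,f)(\dot Z,w)=\Psi_Z^*\big(\mathcal L_W\alpha_f+w\,\alpha_f\big),
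\]
where $W:=\frac{\diff}{\diff\epsilon}\big|_{\epsilon=0}\Psi_{Z+\epsilon\dot Z}\circ\Psi_Z^{-1}$. The map $\dot Z\mapsto W$ is an isomorphism of the space of invariant vector fields, which is smooth tame together with its inverse.

Let $\beta$ be an odd 1-form. Since $\iota_*X_f=-X_f$, the function $h:=\beta(X_f)$ is even. Let $(u,w)$ be given by Proposition~\ref{p:cohomological}. The form $\beta-\diff u-w\,\alpha_f$ vanishes on $X_f$, and therefore equals $\diff\alpha_f(W',\cdot)$ for a unique vector field $W'$ tangent to $\ker\alpha_f$. The vector field $W:=uX_f+W'$ is $\iota$-invariant, and Cartan's formula gives
\[
\mathcal L_W\alpha_f+w\,\alpha_f=\diff u+\diff\alpha_f(W',\cdot)+w\,\alpha_f=\beta.
\]
Hence $\diff\Phi$ has a smooth tame family of right inverses near $(0,0)$. By the Nash--Moser theorem \cite[Theorem~III.1.1.3]{Ham82}, the map $\Phi$ has a smooth tame right inverse on a neighborhood of $\alpha_0$, sending $\alpha_0$ to $(0,0)$.
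\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
We apply Theorem~\ref{t:conjugacy} to the contact form $\alpha$ of Proposition~\ref{p:example}. The metric $e^{2f}g_0$ is as close to $g_0$ as we wish, and its geodesic flow is smoothly conjugate, with the same time parametrization, to the Reeb flow of $\alpha$. Its closed geodesics are therefore non-degenerate, and $N(T)=N_\alpha(T)$.
\end{proof}

\end{document}
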